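\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fb}{\mathfrak{b}}

\begin{document}

\title[The sharp constant in Wolff-type inequalities]{The sharp constant in variable coefficient Wolff-type inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The variable coefficient decoupling inequality of Beltran--Hickman--Sogge is established with a constant of optimal order for phases of definite curvature, in all dimensions and for all exponents. These phases include the ones arising from wave equations on Riemannian manifolds. At the critical exponent $p=2(n+1)/(n-1)$ a weak-type inequality holds with no loss, and in the strong-type inequality the factor $\lambda^{\varepsilon}$ is replaced by $(\log\lambda)^{1/p}$. This power of the logarithm cannot be lowered.
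\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Variable coefficient decoupling}
Let $n\geq2$ and write $z=(x,t)\in\R^n\times\R$. Fix a smooth function $a_1$ supported in the unit ball of $\R^{n+1}$ and a smooth function $a_2$ supported in $\{\xi:1/2\leq\xi_n\leq2,\ |\xi_j|\leq\xi_n\}$. Let $\phi(z;\xi)$ be real, smooth for $\xi\neq0$ and homogeneous of degree 1 in $\xi$. The following conditions are imposed on the support of $a:=a_1\otimes a_2$:
\begin{itemize}
\item[H1)] $\partial^2_{\xi z}\phi$ has rank $n$.
\item[H2$^+$)] If $G(z;\xi)$ spans the kernel of $\partial^2_{\xi z}\phi(z;\xi)$, then $\partial^2_{\eta\eta}\langle\partial_z\phi(z;\eta),G(z;\xi)\rangle|_{\eta=\xi}$ has $n-1$ non-zero eigenvalues, all of one sign.
\end{itemize}
The sign requirement is automatic for $n=2$. In every dimension it holds for the phases which represent the wave propagator on a Riemannian manifold.

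For $\lambda\geq2$ let
\[
T^\lambda f(z):=\int e^{i\lambda\phi(z/\lambda;\xi)}a_1(z/\lambda)a_2(\xi)f(\xi)\ud\xi .
\]
Define $\tilde T^\lambda$ in the same way, with $a_1$ replaced by a cut-off equal to 1 near its support. As in \cite{BHS}, partition the support of $a_2$ into plates $\theta$, that is, sectors of aperture about $\lambda^{-1/2}$, write $f_\theta:=\one_\theta f$ and put
\[
\|\tilde T^\lambda f\|_{L^q_{\mathrm{dec}}}:=\Big(\sum_\theta\|\tilde T^\lambda f_\theta\|_{L^q(\R^{n+1})}^q\Big)^{1/q}.
\]
Finally, let $\bar p_n:=\frac{2(n+1)}{n-1}$ and
\[
\alpha(q):=\begin{cases}\frac{n-1}{2}\big(\frac12-\frac1q\big)&\text{if }2\leq q\leq\bar p_n,\\[2pt] (n-1)\big(\frac12-\frac1q\big)-\frac1q&\text{if }\bar p_n\leq q\leq\infty.\end{cases}
\]
The main theorem of Beltran, Hickman and Sogge \cite[Theorem 1.4]{BHS}, which needs no sign requirement, states that
\begin{equation}\label{BHS}
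\|T^\lambda f\|_{L^q}\lesssim_{\varepsilon,M}\lambda^{\alpha(q)+\varepsilon}\|\tilde T^\lambda f\|_{L^q_{\mathrm{dec}}}+\lambda^{-M}\|f\|_{L^2}
\end{equation}
for all $\varepsilon,M>0$. This article determines what should stand in place of $\lambda^\varepsilon$.

\begin{theorem}\label{main}
Suppose H1) and H2$^+$) hold and let $p=\bar p_n$. For every $M>0$,
\begin{align}
\|T^\lambda f\|_{L^{p,\infty}}&\lesssim_{M,\phi,a}\lambda^{\alpha(p)}\|\tilde T^\lambda f\|_{L^p_{\mathrm{dec}}}+\lambda^{-M}\|f\|_{L^2},\label{weak}\\
\|T^\lambda f\|_{L^{p}}&\lesssim_{M,\phi,a}\lambda^{\alpha(p)}(\log\lambda)^{1/p}\|\tilde T^\lambda f\|_{L^p_{\mathrm{dec}}}+\lambda^{-M}\|f\|_{L^2}.\label{strong}
\end{align}
For all other $2\leq q\leq\infty$, the inequality \eqref{BHS} holds with $\varepsilon=0$.
\end{theorem}

The substance of the theorem is the weak-type bound at the critical exponent; the remaining assertions are obtained by interpolation. The logarithm is necessary already for the standard cone.

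\begin{proposition}\label{sharp}
Let $\phi=\langle x,\xi\rangle+t|\xi'|^2/2\xi_n$, where $\xi=(\xi',\xi_n)$, and suppose $a=1$ near $(0;e_n)$. If $M$ is large, then $(\log\lambda)^{1/p}$ cannot be replaced by $o((\log\lambda)^{1/p})$ in \eqref{strong}.
\end{proposition}

Theorem~\ref{main} does not cover phases of indefinite signature; see \S\ref{open}.

\subsection{Earlier work}
Decoupling for the cone originates with Wolff \cite{Wolff}. The sharp exponents were found by Bourgain--Demeter \cite{BD} and carried over to variable coefficients in \cite{BHS}, with local smoothing as the intended application. The range for local smoothing has since been enlarged, both on manifolds \cite{GLMX,GHLW,Wang} and in euclidean space \cite{GWZ,WangExp}. At large exponents, endpoint local smoothing estimates go back to \cite{HNS,LS}.

For the decoupling constant itself, Guth--Maldague--Wang \cite{GMW} obtained a polylogarithmic bound for the parabola. Recent preprints treat the critical constant for the parabola \cite{Par} and for the paraboloid in $\R^3$ \cite{Par3}, and the subcritical constant for positively curved hypersurfaces \cite{Sub}. See \cite{HK,DFGGL,Wei} for the related periodic Strichartz estimates. The usual passage from the paraboloid to the cone, like the passage to variable coefficients in \cite{BHS}, loses a constant at each of unboundedly many steps and so does not preserve such bounds. The inequalities \eqref{weak} and \eqref{strong} appear to be new even for the phase of Proposition~\ref{sharp}. The only decoupling result used below is the refined decoupling inequality for that phase, with its usual $\varepsilon$-loss.

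\section{A proof of the weak-type inequality}

\subsection{An outline of the argument}
The problem is recast in terms of wave packet transforms at varying angular scales, in the spirit of Smith \cite{Smith}. The packets passing through a given point of space-time form a \emph{sheet}. Refined decoupling, used once and at a bounded ratio of scales, shows that the large packets of a near-extremiser lie on few sheets (Lemma~\ref{sheets}).

These sheets are then followed to finer scales. As in \cite{Wolff}, sheets attached to different times are essentially orthogonal unless they touch. The contacts are cut away by a procedure whose losses are summable over the scales (Lemmas~\ref{split} and~\ref{step}). Contacts between large packets are rare unless those packets nearly fill a ball in the Heisenberg group (Lemma~\ref{ruled}). A high--low argument (Lemma~\ref{highlow}) shows that this in turn is rare until the sheets become dense on a large scale. They are therefore sorted by density, somewhat as in \cite{HNS}, and $L^2$ orthogonality is applied to each class at the scale where it becomes dense.

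\subsection{Properties of the phase}
Throughout, $d:=n-1$ and $p:=\bar p_n=2+4/d$. In this section $\lambda$ is a large power of 4, $h:=\lambda^{-1/2}$, and a \emph{scale} is a dyadic number $\kappa\in[h,1]$. Write $\omega(\xi):=\xi'/\xi_n$. It will be shown in \S\ref{deduce} that it suffices to consider phases $\xi_n\varphi(z;\omega(\xi))$ with
\begin{equation}\label{normal}
\varphi(z;\omega)=\varphi_\circ(z;\omega)+\lambda\mathcal E(z/\lambda;\omega),\qquad\varphi_\circ(z;\omega):=x_n+\langle x',\omega\rangle+t|\omega|^2/2 .
\end{equation}
Here $\mathcal E$ is supported in a fixed ball and $|\partial^\beta\mathcal E|\leq C_\beta\epsilon_0$. Implicit constants may depend on the ball and the $C_\beta$, but not on $\epsilon_0$, which is chosen last. All angular variables $\omega$ stay in a fixed bounded set.

The map $\Upsilon_{\omega,\kappa}(z):=(\kappa\partial_\omega\varphi(z;\omega),\varphi(z;\omega),\kappa^2t)$ is a diffeomorphism of $\R^{n+1}$ with Jacobian $\sim\kappa^{d+2}$, and is bi-Lipschitz for $\kappa=1$. Define the metric
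\[
\varrho_{\omega,\kappa}(z,\tilde z):=|\Upsilon_{\omega,\kappa}(z)-\Upsilon_{\omega,\kappa}(\tilde z)|,
\]
whose unit balls are the usual curved planks. One has
\begin{gather}
|z-\tilde z|\lesssim|t-\tilde t|+\kappa^{-1}\varrho_{\omega,\kappa}(z,\tilde z)\lesssim\kappa^{-2}\varrho_{\omega,\kappa}(z,\tilde z),\label{lip}\\
\varrho_{\tilde\omega,\kappa'}\lesssim R^2\varrho_{\omega,\kappa}\quad\text{if }R\geq1\text{ and }\kappa'+|\omega-\tilde\omega|\lesssim R\kappa.\label{compare}
\end{gather}
Indeed, the $\omega$-derivatives of $\varphi(z;\cdot)-\varphi(\tilde z;\cdot)$ are $O(|z-\tilde z|)$, so \eqref{compare} follows from \eqref{lip} and Taylor's theorem. In the coordinates $y=\Upsilon_{\omega,\kappa}(z)$, Taylor's theorem also gives, for $|v|\lesssim1$,
\begin{equation}\label{rescale}
\varphi(z;\omega+\kappa v)=\varphi_\circ(y;v)+\mathcal E'(y;v),\qquad|\partial_y^\alpha\partial_v^\beta\mathcal E'|\lesssim\epsilon_0(\lambda\kappa^2)^{1-|\alpha|}.
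\end{equation}
Let $G(v):=\varphi(z;\omega+\kappa v)-\varphi(\tilde z;\omega+\kappa v)$. By \eqref{rescale}, all derivatives of $G$ are $O(|y-\tilde y|)$, and $|G|+|\partial G|\gtrsim|y-\tilde y|$ when $|y-\tilde y|\gg\kappa^2|t-\tilde t|$. Hence, for $\mathfrak s$ supported in a fixed compact subset of $\R^d\times(0,\infty)$, integration by parts gives
\begin{equation}\label{decay}
\Big|\iint e^{i\sigma G(v)}\mathfrak s(v,\sigma)\ud v\ud\sigma\Big|\lesssim_M\|\mathfrak s\|_{C^M}\Big(1+\frac{\varrho_{\omega,\kappa}(z,\tilde z)}{1+\kappa^2|t-\tilde t|}\Big)^{-M}.
\end{equation}

\subsection{Wave packet transforms}
Let $\Xi(r):=\{\xi:1/r<\xi_n<r,\ |\omega(\xi)|<r\}$. Using a cut-off in $\xi$, take $\Phi(z;\xi)$ equal to $\xi_n\varphi(z;\omega(\xi))$ on $\Xi(7)$ and to $\langle x,\xi\rangle$ off $\Xi(8)$. Put
\[
Tf(x,t)=T_tf(x):=\int e^{i\Phi(z;\xi)}f(\xi)\ud\xi .
\]
Then $T_t$ is invertible on $L^2$. Up to a constant factor, $T_tT_t^*$ is a semiclassical pseudodifferential operator in the variable $x/\lambda$, with parameter $1/\lambda$ and symbol $1+O(\epsilon_0)$ in $S(1)$. By Beals's theorem the same holds for its powers of order $-1/2$ and $-1$ (see \cite[Chapters 4 and 8]{Zw}). Consequently the unitary operator $(T_tT_t^*)^{-1/2}T_t$ and the operator $(T_t^*)^{-1}$ have kernels $e^{i\Phi}A$ and $e^{i\Phi}A'$, where
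\[
|\partial_z^\alpha\partial_\xi^\beta A|+|\partial_z^\alpha\partial_\xi^\beta A'|\lesssim\lambda^{-|\alpha|},\qquad A=(2\pi)^{-n/2}+O(\epsilon_0).
\]

Let $g$ be the density of $\sum_{i\geq1}2^{-i}U_i$, where the $U_i$ are independent and uniform on $B(0,1/10)\subset\R^d$. It is smooth. With $g_\kappa:=\kappa^{-d}g(\cdot/\kappa)$, one has $g_\kappa=\pi_{\kappa,\kappa'}*g_{\kappa'}$ for scales $\kappa'<\kappa$, where $\pi_{\kappa,\kappa'}\lesssim\kappa^{-d}$ is a probability density supported in $B(0,\kappa/10)$.

For $\gamma=(z,\omega)\in\Gamma:=\R^{n+1}\times\R^d$ define $\psi^\kappa_\gamma\in L^2(\Xi(6))$ by
\[
\psi^\kappa_\gamma(\xi):=\|g\|_2^{-1}g_\kappa(\omega(\xi)-\omega)\overline{A(z;\xi)}e^{-i\Phi(z;\xi)},
\]
and set
\[
W_\kappa f(\gamma):=\langle f,\psi^\kappa_\gamma\rangle,\qquad\mathrm dm_\kappa:=\kappa^{d+2}\ud z\ud\omega,\qquad W_\kappa^*c:=\int c(\gamma)\psi^\kappa_\gamma\ud m_\kappa .
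\]
Norms of functions at scale $\kappa$ refer to $m_\kappa$. For a set $I$ of times, $\Gamma_I$ is the part of $\Gamma$ where $t\in I$, and $\one_I$ is its indicator. A \emph{grid} at scale $\kappa$ is a partition of $\R$ into intervals of length $\kappa^{-2}$. The construction and \eqref{decay} give three properties.
\begin{itemize}
\item[W1)] If $|I|=\kappa^{-2}$, then $W_\kappa\colon L^2(\Xi(6))\to L^2(\Gamma_I)$ is an isometry. In particular, $f=W_\kappa^*(\one_IW_\kappa f)$.
\item[W2)] $\psi^\kappa_{z,\omega}=\int\psi^{\kappa'}_{z,\omega+v}\,\pi_{\kappa,\kappa'}(v)\ud v$ for $\kappa'<\kappa$.
\item[W3)] For $b\in C_c^\infty(\Xi(6))$ and $\kappa'\leq\kappa$,
\[
|\langle b\psi^\kappa_\gamma,\psi^{\kappa'}_{\tilde\gamma}\rangle|\lesssim_M\|b\|_{C^M}\kappa^{-d}\one_{|\omega-\tilde\omega|\leq\kappa/5}\Big(1+\frac{\varrho_{\tilde\omega,\kappa'}(z,\tilde z)}{1+\kappa'^2|t-\tilde t|}\Big)^{-M}.
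\]
\end{itemize}
For a positive measure $\nu$ on $\Gamma$, of mass $\|\nu\|$, put
\[
\cK_{\kappa,\kappa'}\nu(\tilde\gamma):=\kappa^{-d}\int_{|\omega-\tilde\omega|\leq\kappa}\big(1+\varrho_{\tilde\omega,\kappa'}(z,\tilde z)\big)^{-n-2}\ud\nu(\gamma),
\]
so that $\int\cK_{\kappa,\kappa'}\nu\ud m_{\kappa'}\lesssim\|\nu\|$. It is also useful to have the maximal function
\[
\cM_\kappa f(\gamma):=\sup_{\mathfrak s}\Big|\kappa^{-d}\int e^{i\Phi(z;\xi)}\mathfrak s\Big(\frac{\omega(\xi)-\omega}{\kappa},\xi_n\Big)f(\xi)\ud\xi\Big|,
\]
where $\mathfrak s$ is supported in $B(0,1)\times[1/6,6]$ and $\|\mathfrak s\|_{C^{n+2}}\leq1$. If $f$ is supported in $\Xi(3)$, then W1) and \eqref{decay} give $\cM_\kappa f\lesssim\cK_{2\kappa,\kappa}(\one_I|W_\kappa f|m_\kappa)$ on $\Gamma_I$. Thus $\cM_\kappa f$ inherits the $L^q$ and $L^{p,\infty}$ bounds of $W_\kappa f$.

For $r=2,3,5$ fix $b_r\in C_c^\infty(\Xi(r+1))$ with $\one_{\Xi(r)}\leq b_r\leq1$. Write $f[c]:=b_2W_h^*c$.

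\begin{theorem}\label{core}
Suppose $\epsilon_0$ is sufficiently small. If $H$ is an interval of length $\lambda$ and $c$ is a bounded function with compact support in $\Gamma_H$, then for every scale $\kappa$
\[
\|W_\kappa f[c]\|_{L^{p,\infty}(\Gamma_H,m_\kappa)}\lesssim\|c\|_{L^p(m_h)}.
\]
\end{theorem}

Let $\fD$ be the best constant here, for fixed $\lambda$ and $\varphi$ and over all $H$, $c$ and $\kappa$. One may assume $\fD\geq1$. If $H'$ is a translate of $H$ by $O(\lambda)$, then $f[c]=f[c']$ with $c':=\one_{H'}W_h(b_3W_h^*c)$, and $\|c'\|_q\lesssim\|c\|_q$ by W3). The constant on $\Gamma_{H'}$ is therefore $O(\fD)$. From now on all norms are taken over times within $O(\lambda)$ of $H$.

By W1), W3) and interpolation,
\begin{equation}\label{trivial}
\|W_\kappa f[c]\|_q\lesssim(\kappa/h)^{2/q}\|c\|_q\qquad(2\leq q\leq\infty),
\end{equation}
so $\fD$ is finite. Put $\tau_\kappa:=(\kappa/h)^{d/2}$. Since $(\kappa/h)^2=\tau_\kappa^{p-2}$, summing a geometric series gives
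\begin{equation}\label{tall}
\sum_\kappa\big\|W_\kappa f[c\one_{|c|>\theta\tau_\kappa}]\big\|_2^2\lesssim\theta^{2-p}\|c\|_p^p\qquad(\theta>0).
\end{equation}
Frequent use is made of the elementary inequality
\begin{equation}\label{lorentz}
\int|u||w|\lesssim\|u\|_{p,\infty}\|w\|_1^{1-2/p}\|w\|_2^{2/p}.
\end{equation}

\subsection{The structure of near-extremisers}
For $N\geq2$ and each $v_P\in N^{-1}\Z^d\cap B(0,2)$, tile the slab $\R^n\times[0,N^2]$ by planks
\[
P=\{y:|\varphi_\circ(y-y_P;v_P)|\leq1,\ |\partial_v\varphi_\circ(y-y_P;v_P)|\leq N\},\qquad y_P\in\R^n\times\{0\}.
\]
With $\mathfrak s_P$ in a bounded subset of $C_c^\infty(\R^d\times(0,\infty))$, form the wave packets
\[
u_P(y):=N^d\iint e^{i\sigma\varphi_\circ(y-y_P;v)}\mathfrak s_P(N(v-v_P),\sigma)\ud v\ud\sigma .
\]
The following is the conical version \cite[Theorem 2.1]{GHLW} of the refined decoupling inequality of \cite{GIOW}. It is stated there for packets of equal size; the present form follows by sorting the sizes dyadically.

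\begin{theorem}[Refined decoupling]\label{refined}
Let $\delta,\varepsilon>0$, $0\leq a_P\leq1$ and $Q\geq1$. If $\sum_Pa_P\one_{N^\delta P}\leq Q$ on the slab, then
\[
\int_{\R^n\times[0,N^2]}\Big|\sum_Pa_Pu_P\Big|^p\lesssim_{\delta,\varepsilon}N^\varepsilon Q^{2/d}N^{d+2}\sum_Pa_P .
\]
\end{theorem}

Let $0<\delta_0<1$, let $N_0$ be a large dyadic number and put $D_0:=N_0^{\delta_0}$. Given scales $\bar\kappa=N_0\kappa_0$, a grid at scale $\kappa_0$ and a point $\gamma$ lying over an interval $I$ of the grid, define the sheet
\[
\Lambda(\gamma):=\{\tilde\gamma\in\Gamma_I:|\tilde\omega-\omega|\leq\bar\kappa,\ \varrho_{\tilde\omega,\kappa_0}(z,\tilde z)\leq D_0\}.
\]

\begin{lemma}\label{sheets}
Let $N_0$ be large depending on $\delta_0$, and $\epsilon_0$ small depending on $N_0$. Then either $\fD\lesssim N_0^2$, or there exist $c$, scales $\bar\kappa=N_0\kappa_0$ with $\kappa_0\geq N_0h$, and a set $Y\subseteq\{|W_{\kappa_0}f[c]|>1\}$ lying over alternate intervals of a grid, such that
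\[
\fm:=m_{\kappa_0}(Y)\geq D_0^{-1}\fD^p\|c\|_p^p>0
\]
and $Y$ is covered by at most $D_0\fm\bar\kappa^{-d}$ sheets.
\end{lemma}

\begin{proof}
Choose $H$, $f=f[c]$, $\bar\kappa$ and $s$ such that $X:=\Gamma_H\cap\{|W_{\bar\kappa}f|>s\}$ satisfies $s^pm_{\bar\kappa}(X)\geq\fA^p/2$, where $\fA:=\fD\|c\|_p$. If $\bar\kappa<N_0^2h$, then $\fD\lesssim N_0^2$ by \eqref{trivial}. Otherwise fix a grid at scale $\kappa_0$. On each $\Gamma_I$ let $\mathcal Sw:=W_{\bar\kappa}(b_3W_{\kappa_0}^*(\one_Iw))$, so that $W_{\bar\kappa}f=\mathcal SW_{\kappa_0}f$. It is claimed that
\begin{equation}\label{RD}
\|\mathcal Sw\|_p^p\lesssim_{\varepsilon,\delta_0}N_0^\varepsilon\vartheta^{2/d}m_{\kappa_0}(V)\qquad\text{if }|w|\leq\one_V.
\end{equation}
Here one may always take $\vartheta=1$, and one may take $\vartheta=1/D_0$ if $V$ meets every sheet in measure at most $\bar\kappa^d/D_0$.

To see this, fix $I$ and, for each $\omega$, use the coordinates $y=\Upsilon_{\omega,\bar\kappa}(z)$ and $\tilde\omega=\omega+\bar\kappa\tilde v$. In the kernel of $\mathcal S$, replace the phase \eqref{rescale} by $\varphi_\circ$ and $A$ by $(2\pi)^{-n/2}$. This changes the kernel by $O(\epsilon_0N_0^3\bar\kappa^{-d})$ where $|y-\tilde y|\leq N_0^3$, and elsewhere both kernels decay rapidly by \eqref{decay}. By Schur's test the change has $L^p$ operator norm at most $1/N_0$.

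Assign each $\tilde\gamma$ with $|\tilde v|\leq1/5$ to a plank $P\ni\tilde y$ with $|\tilde v-v_P|\lesssim1/N_0$, and let $V_P$ be the part of $V$ assigned to $P$. For fixed $\omega$, the modified operator sends $w$ to $N_0^{-d}\sum_Pa_Pu_P$, where $a_P\sim\kappa_0^{-d}m_{\kappa_0}(V_P)\lesssim1$. Theorem~\ref{refined} always applies with $Q\sim N_0^{d+\varepsilon}$ and a small $\delta$. If $y\in D_0^{1/2}P$, then $V_P\subseteq\Lambda(\gamma)$, so in the second case it applies with $Q\sim N_0^d/D_0$. Integrating in $\omega$ and using $dp=2d+4$ gives \eqref{RD}.

Now decompose $W_{\kappa_0}f$ by size. By W3), the values below a small multiple of $s$ contribute at most $s/3$ to $W_{\bar\kappa}f$. Since $\mathcal S$ has $L^2$ norm at most $N_0$, the values above $N_0^ds$ contribute more than $s/3$ only on a set of measure
\[
O\big(s^{-2}N_0^2(N_0^ds)^{2-p}\fA^p\big)=O(N_0^{-2}s^{-p}\fA^p).
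\]
There remain $O(\log N_0)$ sets $\{s'<|W_{\kappa_0}f|\leq2s'\}$, each of measure $O(s'^{-p}\fA^p)$. From each, successively remove its intersection with any sheet that meets what is left in measure greater than $\bar\kappa^d/D_0$. Call the removed part $Y_{s'}$. By \eqref{RD},
\[
\fA^p\lesssim_{\varepsilon,\delta_0}N_0^\varepsilon\Big(D_0^{-2/d}\fA^p+\max_{s'}s'^pm_{\kappa_0}(Y_{s'})\Big).
\]
Take $\varepsilon$ small compared with $\delta_0$ and choose the best $s'$. Keep the even or the odd intervals, whichever carry more of $Y_{s'}$, and divide $c$ by $s'$.
\end{proof}

\subsection{A high--low estimate}
At scale $\kappa$ put
\[
B(\gamma;N,r):=\{\tilde\gamma:|\tilde\omega-\omega|\leq N\kappa,\ \varrho_{\omega,N\kappa}(z,\tilde z)\leq r\}.
\]
The next lemma combines the high--low method \cite{GSW,GMW} with velocity averaging \cite{GLPS}.

\begin{lemma}\label{highlow}
There is $0<\eta_0<1$, depending only on $n$, with the following property. Let $1\leq N\leq1/\kappa$ be dyadic and let $r$ be large, with $N^2\leq r\leq\kappa/h$. Then the mean of $|W_\kappa f[c]|^2$ over $B(\gamma;N,r)$ is at most $\ell(\gamma)+e(\gamma)$, where
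\[
\|e\|_{p/2,\infty}\lesssim r^{-\eta_0}\fD^2\|c\|_p^2,\qquad\|\ell\|_\infty\lesssim\tau_\kappa^{-2}\|c\|_\infty^2,\qquad\|\ell^*\|_{p/2}\lesssim\|c\|_p^2 .
\]
Here $\ell^*(z,\omega):=\sup\{\ell(\tilde z,\omega):\varrho_{\omega,\kappa}(z,\tilde z)\leq\kappa/h\}$.
\end{lemma}

\begin{proof}
Let $f=f[c]$. Fix $\omega_0$ in an $N\kappa$-net and use the coordinates $y=\Upsilon_{\omega_0,N\kappa}(z)$ and $\omega=\omega_0+N\kappa v$. Only $|v|\leq3$ will be involved, so the $L^q$ operator bounds below may be summed over the net before interpolating.

Let $S(y):=\int_{|v|\leq2}|W_\kappa f|^2\ud v$. For dyadic $\rho$ let $\zeta_\rho$ be the $L^1$-normalised dilate, to radius $\rho^{4/3}$, of a fixed non-negative bump. For $|v|\leq1$ the mean in question is $O(\zeta_{\rho_0}*S)$, where $\rho_0\sim r^{3/4}$ and $2N\leq\rho_0\leq\rho_1:=N\kappa/h$. Write
\[
\zeta_{\rho_0}=\zeta_{\rho_1}+\sum_{\rho_0\leq\rho<\rho_1}\Delta_\rho,\qquad\Delta_\rho:=\zeta_\rho-\zeta_{2\rho}.
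\]
Fix $\rho\in[\rho_0,\rho_1]$ and put $\kappa':=N\kappa/\rho$, $u:=W_{\kappa'}f$ and $F^*:=(N/\rho)^d(\cM_{\kappa'}f)^2$. Since $dp/2=d+2$,
\begin{equation}\label{Fstar}
\|F^*\|_{L^{p/2,\infty}(m_\kappa)}=\|\cM_{\kappa'}f\|^2_{L^{p,\infty}(m_{\kappa'})}\lesssim\fD^2\|c\|_p^2 .
\end{equation}
By W2), $S=\iint\Theta(v,\tilde v)u(y,v)\overline{u(y,\tilde v)}\ud v\ud\tilde v$ with $0\leq\Theta\lesssim N^d$.

Suppose $|v-\tilde v|\geq1/2\rho$. Expand the convolution of $u(\cdot,v)\overline{u(\cdot,\tilde v)}$ with $\zeta_\rho$ or $\zeta_{2\rho}$ as an integral over two frequencies. By \eqref{rescale} the difference of the phases has $y$-gradient $\gtrsim1/\rho$, and its higher $y$-derivatives gain factors of $\rho_1^{-2}$. Integration by parts therefore leaves the phases evaluated at $y$, multiplied by a symbol which is $O(\rho^{-M})$ with all its derivatives, for every $M$. Separating variables by Fourier series, one finds that these pairs contribute $O(\rho^{-1}\int F^*(y,v)\ud v)$. This goes into $e$.

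The rest of $S$ has the form $\int F(y,v)\ud v$. Let $X_v$ be the vector field in $y$ with last component 1 which annihilates the phase \eqref{rescale} and its $v$-gradient at $v$. Then $X_v=(-v,|v|^2/2,1)+O(\epsilon_0)$, with similar bounds for $v$-derivatives, and $|\partial_yX_v|\lesssim\rho_1^{-2}$. Applied to the phase at $\tilde v$, it yields a function vanishing to second order at $\tilde v=v$. Hence
\[
|F|\lesssim F^*,\qquad|X_vF|\lesssim\rho^{-2}F^* .
\]
For $\rho=\rho_1$, where $\kappa'=h$, let $\ell$ be a constant multiple of $\zeta_{\rho_1}*\int F^*\ud v$. As $N^2\kappa/h\leq\rho_1^{4/3}$, the function $\ell^*$ is controlled by a similar average. The bounds for $\ell$ and $\ell^*$ now follow from \eqref{trivial} at scale $h$.

For $\rho<\rho_1$, divide $y$-space into cubes of side $\rho^{3/2}$. On each cube let $V_v$ be the value of $X_v$ at the centre; near the cube, $|V_v-X_v|\lesssim\rho^{-1/2}$. Integrating by parts in the term involving $V_v-X_v$ shows that $|\Delta_\rho*(V_vF)|$ is at most $O(\rho^{-11/6})$ times an average of $F^*$. Thus, for $y$ in the cube,
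\[
\int\Delta_\rho*F(y,v)\ud v=\int_{|v|\leq3}\int_0^1\Delta_\rho*F(y+s\rho^{3/2}V_v,v)\ud s\ud v
\]
up to $O(\rho^{-1/3})$ times an average of $F^*$. The right-hand side is a linear operator in $F$, bounded on $L^1$ and on $L^\infty$. The form of $V_v$ gives $|\{v:|\langle\theta,V_v\rangle|\leq\delta|\theta|\}|\lesssim\delta^{1/2}$. By Plancherel's theorem, the square of the $L^2$ operator norm is therefore
\[
\lesssim\sup_\theta\,\min(1,\rho^{4/3}|\theta|)^2(\rho^{3/2}|\theta|)^{-1/2}\lesssim\rho^{-1/12}.
\]
Interpolation gives a negative power of $\rho$ on $L^{p/2,\infty}$. It remains to use \eqref{Fstar} and sum in $\rho$.
\end{proof}

\subsection{Doubly ruled sets}
A set which is efficiently covered by sheets from two separated sets of times must be dense somewhere. The proof is a multi-scale form of Christ's method of refinements \cite{Christ}.

\begin{lemma}\label{ruled}
For every $\varepsilon>0$ there is $\delta>0$ such that the following holds for large dyadic $N$. Let $N^2\kappa\leq\kappa^*\leq4$, and let $\nu_1,\nu_2$ be finite positive measures whose supports are $N^{-\delta}\kappa^{-2}$-separated in time. Suppose that $\cK_{\kappa^*,\kappa}\nu_i\geq1$ on a set $Z$ for $i=1,2$, and that $Z$ occupies less than a fraction $N^{-\varepsilon}$ of $B(\gamma;N,N^2)$ for every $\gamma\in Z$. Then
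\[
m_\kappa(Z)\leq N^{-\delta}(\|\nu_1\|+\|\nu_2\|).
\]
\end{lemma}

\begin{proof}
Let $l$ be a large integer and $\delta:=l^{-2}$. Let $D$ be a large multiple of $N^\delta$, and let $M$ be dyadic with $M^{l+1}\leq N<(2M)^{l+1}$, so that $D^l\lesssim M^2$. Implicit constants in this proof may depend on $l$, but exponents $C$ depend only on $n$. Suppose the conclusion fails.

\emph{Covering by sheets.} Let $Z'\subseteq Z$ contain at least a quarter of the measure of $Z$, and integrate $\cK_{\kappa^*,\kappa}\nu_i\geq1$ over $Z'$. The part of the kernel with $\varrho>D$ has integral $O(1/D)$. Hence there are a point $(z_i,\omega_i)\in\operatorname{supp}\nu_i$ and a dyadic cube $q$ of side $M^l\kappa$ such that the \emph{$i$-sheet}
\[
\{\gamma:\omega\in q,\ \varrho_{\omega,\kappa}(z,z_i)\leq D\}
\]
meets $Z'$ in measure $\gtrsim|q|/D$. Iterating, $O(Dm_\kappa(Z)/|q|)$ such sheets cover three quarters of $Z$. To each $\gamma$ in one half of $Z$ one may thus assign a 1-sheet and a 2-sheet, with base points $z_1(\gamma)$ and $z_2(\gamma)$.

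Let $Q_i(\gamma):=\kappa^2\partial_\omega^2\varphi(z_i(\gamma);\omega_q)$, where $\omega_q$ is the centre of $q$. By \eqref{lip}, $|Q_1(\gamma)-Q_2(\gamma)|\lesssim D$. Pass to a subset $Z^0$, of measure at least $M^{-C}m_\kappa(Z)$, on which the entries of $Q_1$ and $Q_2$ are constant modulo $M$ to within $M^{-2}$.

\emph{Refinement.} For $0\leq j\leq l$, say that two points of $Z^0$ are in the same \emph{$(i,j)$-class} if they have the same $i$-sheet and their angles lie in the same dyadic cube of side $M^j\kappa$. The \emph{density} of such a class is its measure divided by $(M^j\kappa)^d$, and is at most $M^C$. By the bound on the number of sheets, the classes of density below $M^{-C}$ carry a negligible part of $Z^0$ if $C$ is large. By pigeonholing there are numbers $\theta_{i,j}\in[M^{-C},M^C]$ and a subset, of measure $\gtrsim(\log N)^{-2l-2}m_\kappa(Z^0)$, which only meets $(i,j)$-classes with density in $[\theta_{i,j},2\theta_{i,j}]$.

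From this subset repeatedly delete any class of which less than a fraction $1/D$ remains. The total loss is at most $(2l+2)m_\kappa(Z^0)/D$, so a non-empty set $Z^1$ survives. For $1\leq j<l$, every $(i,j+1)$-class meeting $Z^1$ contains at least $\beta_{i,j}M^{2d}$ of the $(i,j-1)$-classes meeting $Z^1$, where
\begin{equation}\label{telescope}
\beta_{i,j}:=\frac{\theta_{i,j+1}}{2D\theta_{i,j-1}},\qquad\prod_{j=1}^{l-1}\beta_{i,j}\geq M^{-C}.
\end{equation}

\emph{Heisenberg coordinates.} Fix $\gamma_0\in Z^1$, with cube $q$, and put $z_0:=z_1(\gamma_0)$. Let $Z_r$ be the set of points of $Z^1$ reached from $\gamma_0$ in at most $r\leq3l$ moves, each move staying inside one class. All base points involved lie within $O(D\kappa^{-2})$ of $z_0$. A move changes each $Q_i$ by $O(D)$, and hence by $O(M^{-2})$. Put
\[
G_z(v):=\varphi(z;\omega_q+\kappa v)-\varphi(z_0;\omega_q+\kappa v).
\]
For these base points the third derivatives of $G_z$ are $O(D\kappa)=O(DN^{-2})$. Therefore, throughout $q$,
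\[
\partial^2G_{z_1}=O(M^{-2}),\qquad\partial^2G_{z_2}=Q+O(M^{-2}),\qquad Q:=Q_2(\gamma_0)-Q_1(\gamma_0).
\]
Moreover $Q=\kappa^2(t_2-t_1)\mathrm{Id}+O(\epsilon_0\kappa^2|z_2-z_1|)$. By \eqref{lip} and the separation in time, $\|Q\|+\|Q^{-1}\|\lesssim D$.

Give $\R^d\times\R^d\times\R$ the Heisenberg product
\[
(v,y,s)(\tilde v,\tilde y,\tilde s)=(v+\tilde v,\,y+\tilde y,\,s+\tilde s+\langle y,\tilde v\rangle)
\]
and a left-invariant homogeneous metric. Balls of radius $r$ have volume $\sim r^{2d+2}$. Let $\mathbf j(z,\omega_q+\kappa v):=(v,\partial G_z(v),G_z(v))$.

Fix $1\leq j<l$ and normalise by the group dilation of ratio $M^{-j-1}$. By Taylor's theorem, for a move $\gamma\to\tilde\gamma$ inside a $(1,j+1)$-class or a $(2,j+1)$-class, the normalised increment $\mathbf j(\gamma)^{-1}\mathbf j(\tilde\gamma)$ equals
\[
(u,0,0)\quad\text{or}\quad(u,Qu,\tfrac12\langle Qu,u\rangle)
\]
respectively, up to $O(DM^{-2})$. Here $u=O(1)$ is the normalised increment of $v$. Three moves of types $1,2,1$ produce, with the same error,
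\[
\Pi(u_1,u_2,u_3):=\big(u_1+u_2+u_3,\ Qu_2,\ \tfrac12\langle Qu_2,u_2\rangle+\langle Qu_2,u_3\rangle\big).
\]

\emph{Counting.} Start from any point of $Z_r$, and at each of the three moves choose one point of $Z^1$ from every available $(i,j-1)$-class. The resulting triples lie in distinct boxes of side $M^{-2}$, whose union $U$ satisfies $|U|\geq\beta_{1,j}^2\beta_{2,j}$. On half of $U$ one has $|u_2|\gtrsim|U|$, and so $|Qu_2|\gtrsim|U|/D$. Fubini's theorem then gives $|\Pi(U)|\gtrsim D^{-C}|U|^2$.

In the normalised metric, every point of $\Pi(U)$ is within $O(D/M)$ of an endpoint, and every endpoint is within $O(D)$ of the starting point. Let $\mathcal N_j(E)$ be the number of balls of radius $M^j$ needed to cover $\mathbf j(E)$. Using starting points which are $CDM^{j+1}$-separated, one obtains
\[
\mathcal N_j(Z_{r+3})\gtrsim D^{-C}\beta_{1,j}^4\beta_{2,j}^2M^{2d+2}\mathcal N_{j+1}(Z_r).
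\]
Together with \eqref{telescope}, this yields $\mathcal N_1(Z_{3l})\geq M^{-C}N^{2d+2}$.

Each point of $Z_{3l}$ lies in a $(1,0)$-class of measure at least $M^{-C}\kappa^d$, whose image under $\mathbf j$ has diameter $O(D)\ll M$. The union of these classes thus has measure at least $M^{-C}N^{2d+2}\kappa^d$. By \eqref{compare} it lies in $\{\omega\in q,\ \varrho_{\omega_q,N\kappa}(z,z_0)\lesssim DN^2\}$, so it is covered by $O(D^{n+1})$ sets $B(\gamma;N,N^2)$ with $\gamma\in Z$. Each of these has measure $\sim N^{2d+2}\kappa^d$. Hence $Z$ occupies a fraction at least $N^{-C/l}$ of one of them, which is a contradiction for large $l$.
\end{proof}

\subsection{Passing to a finer scale}
A \emph{state} at scale $\kappa$ consists of a finite complex measure $\mu$ on $\Gamma$, a grid at scale $\kappa$, and a \emph{margin} $r\in[4,5]$. For $I$ in the grid let $\Psi_I(\mu):=\int_{\Gamma_I}\psi^\kappa_\gamma\ud\mu$. Define
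\[
\operatorname{size}\mu:=\|\mu\|+E(\mu),\qquad E(\mu):=\sum_I\|\Psi_I(\mu)\|^2_{L^2(\Xi(r))},\qquad\langle f,\mu\rangle:=\sum_I\langle f,\Psi_I(\mu)\rangle .
\]
Let $f$ be supported in $\Xi(3)$, and put $w:=W_\kappa(b_3\Psi_I(\mu))$ on $\Gamma_I$. Then
\begin{equation}\label{terminal}
|\langle f,\mu\rangle|\leq\int|W_\kappa f||w|,\qquad|w|\lesssim\cK_{\kappa,\kappa}|\mu|,\qquad\|w\|_2^2\leq E(\mu).
\end{equation}
For a positive measure $\nu$, let $\cJ\nu$ be the measure whose $m_\kappa$-density at $\tilde\gamma\in\Gamma_I$ is
\[
\kappa^{-d}\int_{\Gamma_I}\one_{|\omega-\tilde\omega|\leq\kappa/5}\big(1+\varrho_{\tilde\omega,\kappa}(z,\tilde z)\big)^{-2n-4}\ud\nu(\gamma).
\]

Let $L$ be a large dyadic number. Call $\chi\colon\Gamma\to[0,1]$ \emph{$L$-slow} if
\[
|\chi(\gamma)-\chi(\tilde\gamma)|\lesssim L^{-1/2}\big(1+\varrho_{\omega,\kappa}(z,\tilde z)\big)
\]
whenever $\gamma,\tilde\gamma$ lie over the same interval and $|\omega-\tilde\omega|\leq\kappa$. By \eqref{compare}, for any set $G$ the function
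\[
\chi_G(\gamma):=\min\Big(1,\ \inf_{\tilde\gamma\in G}\big(L^{-1/2}\kappa^{-1}|\omega-\tilde\omega|+L^{-3/2}\varrho_{\tilde\omega,\kappa}(z,\tilde z)\big)\Big)
\]
is $L$-slow, and it vanishes on $G$. From now on $\eta$ denotes a positive constant, depending only on $n$, which may change from line to line.

\begin{lemma}\label{split}
Let $\mu$ be a state and let $1=\sum_i\chi_i$ be a partition into $O(\log L)$ $L$-slow functions. After the margin is reduced by $L^{-\eta}$, there exist a decomposition $\mu=\sum_i\mu_i$ and a function $w_0$ such that $\Psi_I(\mu_i)=W_\kappa^*(\one_I\chi_iw_0)$ within the new margin, and
\begin{gather*}
|w_0|m_\kappa\leq L^{1/10}\cJ|\mu|,\qquad\|w_0\|_2^2\leq E(\mu),\qquad|\mu_i-\chi_i\mu|\leq L^{-1/3}\cJ|\mu|,\\
\sum_i\operatorname{size}\mu_i\leq(1+L^{-1/4})\operatorname{size}\mu .
\end{gather*}
If $\chi_i$ vanishes on $\Gamma_I$, then so does $\mu_i$.
\end{lemma}

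\begin{proof}
Take $0\leq b\leq1$ supported in $\Xi(r)$, equal to 1 on $\Xi(r-L^{-\eta})$, with $\|b\|_{C^{2n+5}}\leq L^{1/20}$. On $\Gamma_I$ put
\[
w_0:=W_\kappa(b\Psi_I(\mu)),\qquad\mu_i:=\chi_i\mu+\big(\chi_iw_0-W_\kappa(b\Psi_I(\chi_i\mu))\big)m_\kappa .
\]
These measures sum to $\mu$, and W1) gives the formula for $\Psi_I(\mu_i)$ where $b=1$. At $\tilde\gamma$, the term in brackets equals
\[
\int_{\Gamma_I}\big(\chi_i(\tilde\gamma)-\chi_i(\gamma)\big)\langle b\psi^\kappa_\gamma,\psi^\kappa_{\tilde\gamma}\rangle\ud\mu(\gamma).
\]
The pointwise bounds therefore follow from W3). They control $\sum_i\|\mu_i\|$, while $\sum_iE(\mu_i)\leq\sum_i\|\chi_iw_0\|_2^2\leq E(\mu)$.
\end{proof}

Let $k$ be a large integer. A state is \emph{$(L,\fn)$-ruled} if there are $\kappa^*\in[L^{k/2}\kappa,2]$ and a positive measure $\nu$ with $\|\nu\|\leq L\fn$ such that
\[
\cK_{\kappa,\kappa}(\one_I|\mu|)\leq\cK_{\kappa^*,\kappa}(\one_I\nu)\quad\text{for every $I$ in the grid,}
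\]
and the measures $\one_I\nu$ are $L^{-3}\kappa^{-2}$-separated in time.

\begin{lemma}\label{step}
The following holds if $k$ is large depending on $n$, and $L$ is large. Let $\mu$ be an $(L,\fn)$-ruled state of size at most $\fn$, at a scale $\kappa\geq L^kh$. Then there exist a coarsening of the grid to scale $\kappa/L$, a measure $\mu'$ and a function $w$ with these properties.
\begin{itemize}
\item[i)] $|\mu'|\leq|\mu|+L^{-1/3}\cJ|\mu|$, and $\mu'$ vanishes over the first old interval in each new interval.
\item[ii)] The angular convolution $\mu^+:=\pi_{\kappa,\kappa/L}*\mu'$, viewed as a state at scale $\kappa/L$ with margin reduced by $L^{-\eta}$, has size at most $(1+L^{-1/4})\operatorname{size}\mu$.
\item[iii)] $|w|\leq L^{1/10}\cK_{\kappa,\kappa}|\mu|$ and $\|w\|_2^2\leq\fn$.
\item[iv)] For every $f=f[c]$ one has $|\langle f,\mu\rangle-\langle f,\mu^+\rangle|\leq\int|W_\kappa f||w|$ and
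\begin{equation}\label{stepbound}
\int_{\{\ell\leq L^{-k}\}}|W_\kappa f||w|\ud m_\kappa\lesssim L^{-\eta}\big(\fn+\fD^p\|c\|_p^p\big).
\end{equation}
Here $\ell$ is given by Lemma~\ref{highlow} with $N=L^{\lfloor k/4\rfloor}$ and $r=N^2$.
\end{itemize}
\end{lemma}

The passage from $\mu$ to $\mu^+$ will be called a \emph{step of ratio $L$}.

\begin{proof}
Number the old intervals consecutively and choose a residue class modulo $L^2$ carrying at most $L^{-2}\|\mu\|$ of the mass. Call its members \emph{discarded}, and begin each new interval with one of them. If $I$ is an old interval inside a new interval $I'$, define on $\Gamma_I$
\[
F_1:=\cK_{\kappa,\kappa}(\one_I|\mu|),\qquad F_2:=\cK_{\kappa,\kappa}(\one_{I'\setminus I}|\mu|),\qquad G_I:=\{\min(F_1,F_2)>L^{-C_1}\}.
\]
Let $\chi:=0$ on $\Gamma_I$ if $I$ is discarded, and $\chi:=\chi_{G_I}$ otherwise. Apply Lemma~\ref{split} to $\chi$ and $1-\chi$. Let $\mu'$ be the first piece and $w:=(1-\chi)w_0$. Then i), iii) and, by W2), the first part of iv) hold.

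For ii), one has
\[
E(\mu^+)\leq\sum_{I'}\Big\|b_5\sum_{I\subset I'}W_\kappa^*(\one_I\chi w_0)\Big\|_2^2 .
\]
The diagonal terms contribute at most $E(\mu)$. By W3), the others contribute at most
\[
L^C\int\chi F_1F_2\ud m_\kappa\leq L^{C-C_1}\int(F_1+F_2)\ud m_\kappa\leq L^{-1}\|\mu\|,
\]
provided $C_1=C_1(n)$ is large. With i), this proves ii).

It remains to prove \eqref{stepbound}. Write $\fn':=\fn+\fD^p\|c\|_p^p$ and $\Omega:=\{|W_\kappa f|>1/L\}$. The complement of $\Omega$ contributes at most $L^{-1}\|w\|_1\leq L^{-1/2}\fn$. Over the discarded intervals, $w$ has $L^1$ norm at most $\fn/L$.

Call $\gamma$ \emph{dense} if $\Omega$ occupies at least a fraction $N^{-\eta_0}$ of $B(\gamma;N,N^2)$. At a dense point with $\ell\leq L^{-k}$, one has $e\geq\frac12L^{-2}N^{-\eta_0}$. By Lemma~\ref{highlow} such points have measure $O((L^2N^{-\eta_0})^{p/2}\fn')$, which is at most $\fn'/L$ for large $k$.

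Now let $I$ be an interval which is not discarded. If $\gamma\in\Gamma_I$ and $\chi(\gamma)<1$, then $\gamma$ is close to $G_I$. The ruling and \eqref{compare} show that both $\cK_{2\kappa^*,\kappa}(\one_I\nu)$ and $\cK_{2\kappa^*,\kappa}(\one_{I'\setminus I}\nu)$ are at least $L^{-C}$ at $\gamma$, with $C$ independent of $k$. Apply Lemma~\ref{ruled}, with $\varepsilon=\eta_0$, to the non-dense points of $\Omega\cap\Gamma_I\cap\{\chi<1\}$. Summing in $I$, these points have measure at most $N^{-\delta}L^{C+3}\fn\leq\fn/L$ for large $k$.

By the Cauchy--Schwarz inequality, $w$ therefore has $L^1$ norm $O(L^{-1/2}\fn')$ on $\Omega\cap\{\ell\leq L^{-k}\}$. An application of \eqref{lorentz} completes the proof.
\end{proof}

The ruling will be verified by means of three inequalities, valid for positive $\nu$ and $\kappa''\leq\kappa$:
\begin{equation}\label{dominate}
\begin{aligned}
\cK_{\kappa_1,\kappa''}(\pi_{\kappa,\kappa'}*\nu)&\lesssim\cK_{2\kappa,\kappa''}\nu&&\text{if }\kappa_1\leq\kappa,\\
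\cK_{\kappa_1,\kappa''}(\nu+\cJ\nu)&\lesssim\cK_{2\kappa_1,\kappa''}\nu&&\text{if }\kappa\leq\kappa_1\leq8\kappa,\\
\cK_{\kappa_1,\kappa''}(\one_{\Lambda(\gamma)}m_{\kappa})&\lesssim D_0^{2n+3}\bar\kappa^d\,\cK_{2\bar\kappa,\kappa''}\delta_\gamma&&\text{if }\kappa=\kappa_0\text{ and }\kappa_1\leq8\kappa.
\end{aligned}
\end{equation}
The first follows from the size and support of $\pi_{\kappa,\kappa'}$. The other two follow from \eqref{compare} and Peetre's inequality.

\subsection{Proof of Theorem~\ref{core}}
Fix $k$ as in Lemma~\ref{step}, and then an integer $K$ which is large depending on $k$. Next choose $\delta_0$ small, $N_0$ large and $\epsilon_0$ small, in this order. Implicit constants below are independent of $N_0$, and the exponents $\eta$ are independent of $\delta_0$.

One may assume the second alternative of Lemma~\ref{sheets}. Put $f:=f[c]$ and $\fA:=\fD\|c\|_p$, so that $\fm\lesssim\fA^p\leq D_0\fm$. The initial state, with margin 5, is
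\[
\mu_0:=\frac{W_{\kappa_0}f}{|W_{\kappa_0}f|}\one_Ym_{\kappa_0},\qquad\operatorname{size}\mu_0\leq2\fm,\qquad\langle f,\mu_0\rangle\geq\fm .
\]
It will be propagated along a \emph{trunk}, from which dense pieces are split off as \emph{branches}. Write $[s]$ for the largest dyadic number not exceeding $s$.

\subsubsection*{The trunk}
Define
\[
L_j:=\big[\min(\bar\kappa/\kappa_j,\kappa_j/h)^{1/3K}\big],\qquad\kappa_{j+1}:=\kappa_j/L_j,
\]
and stop at the first $J$ with $\kappa_J<N_0h$. Then $L_j^{3/4}\leq L_i\leq L_j^{4/3}$ for $|i-j|\leq3k$, and the sum over $j$ of any fixed negative power of $L_j$ is $O(N_0^{-\eta})$.

Obtain $\mu_1$ from $\mu_0$ by a step of ratio $L_0$. Now let $1\leq j<J$ and suppose that $\mu_j=\pi_{\kappa_{j-1},\kappa_j}*\mu_{j-1}'$ has been constructed. Partition $\Gamma$ into \emph{tiles}
\[
\Box=\Upsilon_{\omega_q,\kappa_{j-1}}^{-1}(Q)\times q,
\]
where $q$ is a dyadic cube of side $\kappa_{j-1}$ and $Q$ is a dyadic cube of side $L_j^K$. Dilates of a tile are formed by dilating $Q$ and $q$. By \eqref{compare}, a fixed dilate meets $O(1)$ tiles. The \emph{label} of $\Box$ is the largest dyadic $\varkappa\leq\kappa_j$ such that
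\[
|\mu_{j-1}'|(\Box)\geq\varkappa^{d+2}|\Box|,
\]
or zero if there is none. Here $|\Box|$ is Lebesgue measure. Thus the label is the scale at which the tile becomes dense.

Let $G_\varkappa$ be the union of the tiles with label at least $\varkappa$, each with $q$ replaced by $3q$. Apply Lemma~\ref{split} to $\mu_j$, with $L=L_j$ and the partition of unity
\[
\chi_{G_{2\varkappa}}-\chi_{G_\varkappa}\quad(\kappa_jL_j^{-2k}\leq\varkappa\leq\kappa_j)\qquad\text{and}\qquad\chi_{G_\varkappa}\quad(\varkappa=\kappa_jL_j^{-2k}).
\]
The last piece is called \emph{sparse}. A step of ratio $L_j$ applied to it produces $\mu_j'$ and $\mu_{j+1}$.

\subsubsection*{The branches}
Divide each of the other pieces into its parts over the even and the odd intervals. Each part starts a branch $\fb$, of \emph{generation} $j$ and label $\varkappa$. When the branch is at scale $\kappa$, put $R:=\kappa/\varkappa$. If $R\leq N_0$ the branch ends. Otherwise it continues by a step of ratio $L:=[R^{1/k^3}]\leq L_j^{2/k^2}$.

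There are $O((\log L_j)^2)$ states of generation $j$, and their scales satisfy $\kappa/h\geq L_j^{2K}$. Any given label occurs in at most $3k$ generations. Along the trunk and any one branch, the losses of margin add up to less than 1, and the factors $1+L^{-1/4}$ have bounded product.

Let $\fn_\fb$ be the $|\mu_{j-1}'|$-measure of the tiles with label $\varkappa$. Let $\fm_\fb$ be the sum of $\fn_\fb$, the initial size of $\fb$, and $L_j^{-1/16}\fm$. The sparse cut-off removes all the mass coming from the tiles counted by the $\fn_\fb$, so
\[
\|\mu_j'\|\leq\|\mu_{j-1}'\|-\tfrac12\sum_{\fb\text{ of generation }j}\fn_\fb+O(L_j^{-1/4}\fm).
\]
Telescoping this, and the size bounds of Lemmas~\ref{split} and~\ref{step}, gives
\begin{equation}\label{total}
\sum_\fb\fm_\fb\lesssim\fm .
\end{equation}
Put $\fn:=C\fm$ on the trunk and $\fn:=C\fm_\fb$ on $\fb$, with $C$ such that every state has size at most $\fn$.

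The cut-off $\chi$ which defines $\fb$ vanishes on $G_{2\varkappa}$ and is supported in fixed dilates of the tiles with label $\varkappa$. Hence
\begin{equation}\label{source}
\chi|\mu_j|\leq\pi_{\kappa_{j-1},\kappa_j}*\nu_\fb,\qquad\|\nu_\fb\|\lesssim\fn_\fb,
\end{equation}
where $\nu_\fb$ is the restriction of $|\mu_{j-1}'|$ to those tiles of label at most $\varkappa$ which lie within $O(1)$ tiles of a tile of label $\varkappa$. The sparse cut-off satisfies the first inequality as well, with the tiles of label below $\kappa_jL_j^{-2k}$. For the sparse piece put $R:=L_j^{2k}$.

\subsubsection*{Verification of the ruling}
Every operation above preserves the intervals of the current grid. Apply \eqref{dominate} backwards through the preceding $k$ steps of the trunk, or of the branch. This gives the required domination, with $\nu$ a constant multiple of the measure $|\mu'|$ formed $k$ steps earlier. There are two cases in which fewer than $k$ steps are available.
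\begin{itemize}
\item On the trunk, go back to the sheets of Lemma~\ref{sheets}. Then $\kappa^*=2\bar\kappa$ and $\|\nu\|\lesssim D_0^{2n+4}\fm$, which is acceptable for small $\delta_0$.
\item On a branch, go back to \eqref{source} and use a multiple of $\nu_\fb+L_j^{-1/3}|\mu_{j-1}'|$. Its mass is $O(\fm_\fb)$, and $\kappa^*/\kappa\geq L_{j-1}\geq L^{k/2}$.
\end{itemize}
At the first step of the trunk or of a branch, $\nu$ may be restricted to alternate intervals. At later steps it may be restricted to the intervals not discarded at the previous step, whose ratio is at most $L^{3/2}$. This gives the separation in time, so Lemma~\ref{step} applies at every step.

\subsubsection*{Location of the mass}
Let $\mu$ be a state at scale $\kappa$, either in a branch of generation $j$ or the sparse piece of $\mu_j$. Apart from mass $O(L_j^{-1/3}\fm)$, the measure $(\cK_{\kappa,\kappa}|\mu|)m_\kappa$ is dominated by the image of the right-hand side of \eqref{source} under a composition of positive linear operators. These are $1+L^{-1/3}\cJ$, angular convolutions, and finally $\cK_{\kappa,\kappa}$.

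Follow the mass coming from a single tile $\Box$. Each operator moves only a fraction $O(L_j^{-K/2})$ of it further than $L_j^{K/2}$ in the current metric. Since $K$ is large, \eqref{compare} shows that all but a fraction $O(1/L_j)$ stays in a fixed dilate $\Box^+$. On angular marginals, the operators are dominated by convolutions whose masses have bounded product. The angular marginal therefore has density $O(|\mu_{j-1}'|(\Box)/|q|)$. There are two consequences.

First, for a branch there is a union $E_\fb$ of fixed dilates of the tiles with label $\varkappa$ such that
\begin{equation}\label{region}
m_\kappa(E_\fb)\lesssim R^{d+2}\fm_\fb,\qquad\int_{\Gamma\setminus E_\fb}\cK_{\kappa,\kappa}|\mu|\ud m_\kappa\lesssim L_j^{-1/4}\fm .
\end{equation}

Second, suppose a step of ratio $L$ is applied to $\mu$. Then every tile in question has $|\mu_{j-1}'|(\Box)\lesssim R^{-d-2}m_\kappa(\Box)$. Let $c'$ be any coefficient function, and let $\ell$ be associated with $f[c']$ as in Lemma~\ref{step}. If $\{\ell>L^{-k}\}$ meets $\Box^+$ at an angle $\omega$, then the whole slice of $\Box^+$ at that angle lies in $\{\ell^*>L^{-k}\}$. Summing over the tiles,
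\[
\int_{\{\ell>L^{-k}\}}\cK_{\kappa,\kappa}|\mu|\ud m_\kappa\lesssim R^{-d-2}m_\kappa\{\ell^*>L^{-k}\}+L_j^{-1/4}\fm\lesssim L^{-2}\|c'\|_p^p+L_j^{-1/4}\fm,
\]
because $R^{d+2}\geq L^{kp/2+2}$. Thus $w$ has $L^1$ norm $O(L^{-1/8}(\fn+\|c'\|_p^p))$ on this set. By \eqref{lorentz} and \eqref{stepbound},
\begin{equation}\label{gain}
\int|W_\kappa f[c']||w|\lesssim L^{-\eta}\big(\fn+\fD^p\|c'\|_p^p\big)
\end{equation}
at every step other than the first step of the trunk.

\subsubsection*{Summation over the trunk}
The quantity $\langle f,\mu_0\rangle$ is at most the sum of the integrals $\int|W_\kappa f||w|$ over all steps and all final states. For a final state, $w$ is taken from \eqref{terminal}.

By \eqref{gain}, the steps with $j\geq1$ contribute $O(N_0^{-\eta}\fA^p)$. For the first step, split $c$ at the height $\tau_{\kappa_0}/N_0$. The lower part has $\ell\leq L_0^{-k}$ everywhere, so it contributes $O(N_0^{-\eta}\fA^p)$ by \eqref{stepbound}. The upper part contributes $O(N_0^C\|c\|_p^{p/2}\fm^{1/2})$ by \eqref{tall}. The final state $\mu_J$ contributes $O(N_0\|c\|_p\fm^{1-1/p})$ by \eqref{trivial} and \eqref{lorentz}.

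\subsubsection*{Summation over the branches}
Consider a state at scale $\kappa$ in a branch $\fb$ of generation $j$, and put $\bar R:=\max(R,N_0)$. Let $c_{\mathrm{lo}}$ be the part of $c$ where $|c|\leq\bar R^{-d-2}\tau_\kappa$. Apply Lemma~\ref{highlow} with $N=1$ and $r=L_j^{K/2}$, and integrate over a slight enlargement of $E_\fb$. The sets $B(\gamma;1,r)$ are smaller than the tiles, so for large $K$
\[
\int_{E_\fb}|W_\kappa f[c_{\mathrm{lo}}]|^2\lesssim\bar R^{-d-2}\fm_\fb+L_j^{-K\eta_0/2}\fA^2(R^{d+2}\fm_\fb)^{1-2/p}\lesssim\bar R^{-2}\fm_\fb+L_j^{-1}\fA^p .
\]
Use the Cauchy--Schwarz inequality on $E_\fb$, and \eqref{region} with \eqref{lorentz} on its complement. This gives
\[
\int|W_\kappa f[c_{\mathrm{lo}}]||w|\lesssim\bar R^{-1}\fm_\fb+L_j^{-\eta}\fA^p .
\]
By \eqref{total}, these terms add up to $O(N_0^{-\eta}\fA^p)$.

For the rest of $c$, fix the dyadic value of $R$ and sum over the branches. Each branch then occurs at most once, and each scale $\kappa=R\varkappa$ occurs $O(1)$ times.

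If $R\leq N_0$, then \eqref{tall}, \eqref{total} and the Cauchy--Schwarz inequality bound the sum by $O(N_0^C\|c\|_p^{p/2}\fm^{1/2})$. If $R>N_0$, the same argument bounds the contribution of $\{|c|>R\tau_\kappa\}$ by $O(R^{1-p/2}\fA^p)$. To the remaining part, where $\bar R^{-d-2}\tau_\kappa<|c|\leq R\tau_\kappa$, apply \eqref{gain}. As $\kappa$ varies these ranges overlap $O(\log R)$ times, so their total contribution is
\[
\lesssim R^{-\eta}(\fm+\fA^p\log R).
\]
The sum over all $R>N_0$ is therefore $O(N_0^{-\eta}\fA^p)$.

\subsubsection*{Conclusion}
Altogether,
\[
\fm\lesssim N_0^{-\eta}\fA^p+N_0^C\big(\|c\|_p^{p/2}\fm^{1/2}+\|c\|_p\fm^{1-1/p}\big).
\]
Recall that $\fA^p\leq N_0^{\delta_0}\fm$. If $\delta_0<\eta$ and $N_0$ is large, the first term can be absorbed into the left-hand side. Hence $\fm\lesssim N_0^C\|c\|_p^p$, and so $\fD\lesssim N_0^C$. Since $N_0$ is independent of $\lambda$, the theorem follows.\qed

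\section{Proof of the decoupling inequalities}\label{deduce}

\begin{proof}[Proof (of Theorem~\ref{main})]
The first task is to reach the form \eqref{normal}. Absorb $a_2$ into $f$ and let $\varphi(z;\omega):=\phi(z;\omega,1)$. Fix a point $(z_0,\omega_0)$ of the support. After modulating $f$, one may assume $\varphi(z_0;\cdot)=0$. By H1), the functions $(x',x_n):=(\partial_\omega\varphi,\varphi)(z;\omega_0)$ extend to coordinates $(x,t)$ centred at $z_0$. By H2$^+$), the matrix $\partial_t\partial_\omega^2\varphi(0;\omega_0)$ is definite. After linear changes of $\omega$ and $x'$, and possibly a change of sign of $t$, it is the identity. Then
\[
\epsilon_0^{-3}\varphi(\epsilon_0^2x',\epsilon_0^3x_n,\epsilon_0t;\omega_0+\epsilon_0\omega)=\varphi_\circ(z;\omega)+O(\epsilon_0)
\]
in $C^\infty$ on compact sets. Cut off the error outside a large fixed ball.

By compactness, the plates can be divided into $O(1)$ groups, and the support of $a_1$ into $O(1)$ pieces, so that each pair is covered by one such chart. Replace $\lambda$ by a power of 4 comparable to $\epsilon_0^3\lambda$. It then suffices to estimate $Tf$ on $B(0,\lambda/2)$ in terms of the norms of the $Tf_\theta$ on $B(0,3C_0\lambda)$, for a fixed large $C_0$. Here $f=\sum_\theta f_\theta$ is supported in the closure of $\Xi(2)$, and the plates have aperture comparable to $h$.

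Let $H:=[-\lambda/2,\lambda/2]$ and let $c$ be the restriction of $W_hf$ to $\{t\in H,\ |x|\leq C_0\lambda\}$. By W1), \eqref{lip} and \eqref{decay},
\[
Tf=Tf[c]+O(\lambda^{-M}\|f\|_2)\qquad\text{on }B(0,\lambda/2).
\]
Writing $f_\theta=b_2T_t^{-1}T_tf_\theta$ and applying \eqref{decay} gives
\[
|W_hf_\theta(x,t,\omega)|\lesssim_M\int\big(1+\varrho_{\omega,h}((x,t),(\tilde x,t))\big)^{-M}|Tf_\theta(\tilde x,t)|\ud\tilde x .
\]
This kernel has integral $O(h^{-d})$ in either variable. Each $\omega$ involves $O(1)$ plates, and each plate involves a set of $\omega$ of measure $O(h^d)$. Therefore
\begin{equation}\label{coefficients}
\|c\|_q\lesssim\lambda^{\frac d2-\frac{d+1}q}\Big(\sum_\theta\|Tf_\theta\|^q_{L^q(B(0,3C_0\lambda))}\Big)^{1/q}+\lambda^{-M}\|f\|_2 .
\end{equation}
The exponent of $\lambda$ equals $\alpha(q)$ for $q\geq p$.

Since $|Tf[c](z)|\lesssim\int_{|\omega|\leq4}\cM_1f[c](z,\omega)\ud\omega$, Theorem~\ref{core} shows that the linear map $c\mapsto Tf[c]$, with values on $\R^n\times H$, has weak-type $(p,p)$ norm $O(1)$. This proves \eqref{weak}. By \eqref{trivial}, the map has norm $O(1)$ on $L^\infty$ and $O(\lambda^{1/2})$ on $L^2$. Marcinkiewicz interpolation and \eqref{coefficients} give the assertion for $q\neq p$.

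Finally, for dyadic $s>0$ split $c$ at the heights $s/C$ and $s\lambda^{d/4}$. Applying the $L^\infty$, weak-type and $L^2$ bounds to the three parts,
\[
s^p|\{|Tf[c]|>s\}|\lesssim\int_{s/C<|c|\leq s\lambda^{d/4}}|c|^p\ud m_h+\lambda s^{p-2}\int_{|c|>s\lambda^{d/4}}|c|^2\ud m_h .
\]
The sum over $s$ is $O(\|c\|_p^p\log\lambda)$, and \eqref{strong} follows.
\end{proof}

\section{Sharpness of the logarithmic factor}

\subsection{The example}
The lower bound comes from the major arcs of a quadratic Weyl sum, as in Bourgain \cite{Bo}.

\begin{proof}[Proof (of Proposition~\ref{sharp})]
Let $\epsilon$ be a small constant, $N:=\lfloor\epsilon\lambda^{1/2}\rfloor$ and $K:=\lfloor\epsilon N\rfloor$. Let $f$ be a sum of non-negative bumps of integral 1 and radius $\lambda^{-n-1}$, centred at the points $(k/N,1)$ with $k\in\{1,\dots,K\}^d$. Then $\|f\|_2\leq\lambda^C$ and
\[
\|\tilde T^\lambda f\|^p_{L^p_{\mathrm{dec}}}\lesssim\lambda^{n+1}K^d .
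\]
On a ball of radius $\sim\lambda$ one has $|T^\lambda f|=|S(x'/2\pi N,t/4\pi N^2)|+O(1)$, where
\[
S(y,s):=\sum_ke^{2\pi i(\langle k,y\rangle+|k|^2s)}.
\]
For small $\epsilon$ this ball contains full periods.

Let $q\leq K^{1/3}$ be odd, let $r$ be coprime to $q$ and let $b\in\Z^d$. The evaluation of Gauss sums gives $|S|\gtrsim(K/\sqrt q)^d$ whenever $|s-r/q|\leq\epsilon K^{-2}$ and $|y-b/q|\leq\epsilon K^{-1}$. These regions are disjoint. Since $dp/2=d+2$,
\[
\int_{[0,1]^{d+1}}|S|^p\gtrsim K^{d+2}\sum_{q\leq K^{1/3},\ q\text{ odd}}\frac{\#(\Z/q\Z)^\times}{q^2}\gtrsim K^{d+2}\log K .
\]
Thus $\|T^\lambda f\|_p^p\gtrsim\lambda^{n+1}K^{d+2}\log\lambda$. As $K^2\sim\lambda=\lambda^{p\alpha(p)}$, the proposition follows.
\end{proof}

\subsection{Some open problems}\label{open}
It is natural to expect \eqref{weak} for phases of every signature, but this is not proved here. Definiteness is essential in Lemma~\ref{sheets}. If the cone contains linear subspaces of dimension greater than one, then Theorem~\ref{refined} fails, and near-extremisers need not lie on sheets. It would also be interesting to know whether the logarithm in \eqref{strong} is needed for every phase, since the example above depends on arithmetic structure.

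\end{document}
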